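\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\newcommand{\WRTI}{\textsf{regWRTI}}
\newcommand{\WRTL}{\textsf{regWRTL}}
\newcommand{\RTI}{\textsf{regRTI}}
\newcommand{\RTL}{\textsf{regRTL}}

\title{Pool Resolution and regWRTI Simulate Resolution Quasi-Polynomially}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Pool resolution and \WRTI{} are proof systems that model clause-learning search without restarts. Resolution simulates both. The known general simulations in the other direction either add new variables to the formula or have almost exponential cost, and several formulas have been proposed as candidates for a separation.

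We prove that no exponential separation exists. Every CNF with a resolution refutation of size $S$ has a \WRTI{} refutation, and hence a pool refutation, of size $2^{O(\log^{13}S)}$. The formula is not modified, and its clauses may have any width.

It follows that resolution, pool resolution, \WRTL{} and \WRTI{} are quasi-polynomially equivalent. In algorithmic terms, restarts give at most a quasi-polynomial advantage to non-greedy DPLL with clause learning.
\end{abstract}

\noindent\textbf{Keywords:} clause learning, restarts, proof complexity, resolution, pool resolution.

\section{Introduction}

Modern SAT solvers combine backtracking search with two further devices. They \emph{learn} clauses from conflicts, and from time to time they \emph{restart}, abandoning the current assignment while keeping what they have learned. Proof complexity measures the value of such devices by reading a run of the solver as a proof. With suitable decisions and unlimited restarts, clause learning is polynomially equivalent to resolution \cite{BKS04,PD11,AFT11}.

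Beyersdorff and B\"ohm \cite{BB23} carried this programme over to quantified formulas. They turn a solver into a proof system whose proofs record assignments and learned clauses. They then simulate a given refutation clause by clause. A clause need not be derived literally; it only has to become usable by the solver, and a counting argument bounds the cost of making it so. Like the propositional simulations, theirs restarts between one clause and the next. This raises the question of \emph{what can be simulated when there are no restarts}.

Two proof systems were designed for this question. Van Gelder \cite{VG05} introduced \emph{pool resolution}. Buss, Hoffmann and Johannsen \cite{BHJ08} introduced \WRTI{} and showed that it characterises non-greedy DPLL with clause learning. Here \emph{non-greedy} means that the search may continue to branch after a conflict has appeared. In both systems a proof is a depth-first search tree in which no variable is queried twice on a branch and earlier clauses may be reused.

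The strength of these systems relative to resolution has been studied in two ways. One line of work changes the formula. After suitable new variables and clauses are added, restart-free search does simulate resolution \cite{BKS04,HBPV08,BHJ08,BS14}. The other line examines candidates for a separation. Formulas that separate regular from general resolution exponentially \cite{AJPU07} were natural candidates, and the Stone formulas in particular were conjectured to need exponential-size pool refutations. Bonet, Buss and Johannsen \cite{BBJ14} and Buss and Ko{\l}odziejczyk \cite{BK14} found short refutations for these families. More recently, Buss and Thapen \cite{BT26} proposed formulas with a supercritical size--height trade-off as a new candidate. Separations have been proved for solver models with restricted heuristics \cite{LFVPG20}, but they do not apply to the two proof systems.

For an arbitrary, unmodified formula with a resolution refutation of size $S$, the best published upper bound we know of is $2^{O(S\log\log S/\log S)}$. It holds already for tree-like resolution \cite{BIW04} and makes no use of learning. Thus an almost fully exponential separation has remained possible.

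\subsection{Our contributions}

\subsubsection{A quasi-polynomial simulation}

Our main result excludes any such separation.

\begin{thm}\label{thm:main}
If a CNF $F$ has a resolution refutation of size $S$, then $F$ has a \WRTI{} refutation of size $2^{O(\log^{13}S)}$. It can be computed from the resolution refutation within the same time bound.
\end{thm}

Hence resolution, pool resolution, \WRTL{} and \WRTI{} are quasi-polynomially equivalent (Corollary~\ref{cor:equiv}). By contrast, regular resolution has no such simulation \cite{AJPU07}.

The theorem has three limits. The overhead is quasi-polynomial, and we make no claim about polynomial simulations. The search is non-greedy. Finally, we use pool resolution in Van Gelder's original sense, which allows degenerate inferences; some later papers use the name for the more restrictive system \RTL.

\subsubsection{Our framework: replacing restarts}

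Like \cite{BB23}, we formalise the search as a proof system. We ask only that a clause become \emph{known}, meaning that some subclause has been learned. What is needed is a substitute for the restart.

Below a conflict, every branch can be closed immediately. A complete decision tree on a set $Y$ of about $\log S$ variables, placed below a conflict, therefore offers $S$ consecutive places at which to learn. This works provided that the learned clauses do not mention $Y$. The constructions of \cite{HBPV08,BHJ08} obtain both the conflict and the set $Y$ from new variables. We obtain them from the formula itself, in three steps.

\begin{itemize}
\item We \emph{hide} $Y$ by pretending that its variables have fixed values. Tracing the refutation back from the empty clause then leads to an axiom that is false under the pretended values, though perhaps not under the real ones. A combinatorial game shows that polylogarithmically many attempts, with well-chosen sets $Y$, find an axiom that is really false.
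\item The attempts need consecutive places of their own. These come from a set $Z$ of only $O(\log\log S)$ variables, for which we can afford to follow all assignments simultaneously.
\item Below a conflicting assignment, the first two steps refute the assignments that differ from it in one variable. Starting from a single short axiom, this spreads the conflict over all assignments to the variables of that axiom.
\end{itemize}

Several ingredients are known. Branching on frequent literals to remove wide clauses comes from \cite{CEI96,BW01}. Branching in order to learn a missing clause, and charging the resulting side branches to that clause, comes from \cite{BBJ14}. Our treatment of $Z$ is a form of Davis--Putnam elimination \cite{DP60}, and reading a strategy as a derivation is standard \cite{Pud00}.

\subsection{Organisation}

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:framework} defines search trees and shows how to learn many clauses at once. Section~\ref{sec:game} analyses the game, and Section~\ref{sec:replay} uses it to replay a refutation below a conflict. Section~\ref{sec:sim} proves Theorem~\ref{thm:main}. Section~\ref{sec:order} draws consequences, and Section~\ref{sec:conclusion} lists open questions.

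\section{Preliminaries}\label{sec:prelim}

\subsection{Clauses and assignments}

Logarithms are binary. A \emph{clause} is a set of literals, and $\bot$ is the empty clause. A CNF $F$ is a set of non-tautological clauses, called its \emph{axioms}.

Assignments may be partial. For an assignment $\alpha$, let $[\alpha]$ be the clause consisting of all literals that $\alpha$ makes false. Thus $\alpha$ \emph{falsifies} $C$ if $C\subseteq[\alpha]$. A clause $C$ \emph{survives} $\alpha$ if $\alpha$ makes none of its literals true, and in that case we put $C|_\alpha:=C\setminus[\alpha]$. We write $\alpha^x$ for $\alpha$ with the value of $x$ flipped, and $\alpha\setminus Y$ for $\alpha$ with the variables in $Y$ unassigned.

\subsection{Resolution and trees with lemmas}

A \emph{w-resolution} inference with \emph{pivot} $y$ derives $(C'\setminus\{y\})\cup(C''\setminus\{\bar y\})$ from two clauses $C'$ and $C''$. It is a \emph{resolution} inference if $y\in C'$ and $\bar y\in C''$. A resolution refutation of size $S$ is a sequence $\pi=(C_1,\dots,C_S)$ with $C_S=\bot$ in which every clause is an axiom or is obtained by resolution from earlier clauses.

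\begin{defi}[\cite{BHJ08}]
A \WRTL{} refutation of $F$ is an ordered binary tree labelled with clauses such that:
\begin{itemize}
\item the root is labelled $\bot$;
\item every inner node is obtained from its children by w-resolution;
\item no variable is a pivot twice on a branch;
\item every leaf carries an axiom or a \emph{lemma}, that is, the clause of a node that comes earlier in post-order.
\end{itemize}
It is a \WRTI{} refutation if every lemma is the clause of an earlier node whose subtree is an \emph{input derivation}. This means that all inferences of the subtree are resolution inferences and have a leaf among their premises. The \emph{size} is the number of nodes.
\end{defi}

The systems \RTL{} and \RTI{} arise by allowing only resolution inferences. \emph{Pool resolution} \cite{VG05} is defined like \WRTL, but with \emph{degenerate} resolution, which copies one of the premises when a pivot literal is missing; see \cite{BK14} for this formulation. Resolution polynomially simulates all these systems, even if weakening is added, by the usual subsumption argument. For the corollaries we use two further facts.

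\begin{prop}\label{prop:known}
\begin{enumerate}
\item[(a)] A \WRTL{} refutation can be converted into a pool refutation of no greater size {\rm\cite{BK14}}.
\item[(b)] \WRTI{} is polynomially equivalent to the non-greedy runs of the restart-free clause-learning scheme \textsc{DLL-L-UP} {\rm\cite{BHJ08}}.
\end{enumerate}
\end{prop}

\subsection{Standing assumptions}

Until the end of Section~\ref{sec:sim} we fix $F$ and a resolution refutation $\pi=(C_1,\dots,C_S)$. We may assume that $\pi$ contains no tautologies and no unused clauses, and that every axiom of $F$ occurs in $\pi$. Every variable of $F$ is then a pivot of $\pi$. So $F$ has at most $S$ axioms and at most $S$ variables.

Let $\lambda_0$ be a sufficiently large absolute constant, and put
\[
\lambda:=\max(\lambda_0,\lceil\log S\rceil+1),\qquad r:=\lceil 4\log\lambda\rceil,\qquad q:=2^r,\qquad v:=q^2\lambda,\qquad K:=\lambda^{10}.
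\]
Then $S\le 2^{\lambda-1}$, $\lambda^4\le q<2\lambda^4$ and $v<4\lambda^9$. We use without further comment inequalities that hold for all large $\lambda$.

\section{Our framework: restart-free search as a proof system}\label{sec:framework}

\begin{defi}[search trees]
A \emph{search tree} for $F$ is an ordered binary decision tree on the variables of $F$ that queries no variable twice on a branch. Either value of a variable may be explored first. We identify a node with the assignment made on the way to it.

The tree is traversed from left to right while a set of \emph{stored} clauses is maintained, initially $F$. When a leaf $\rho$ is reached, one of the following must hold.
\begin{itemize}
\item \emph{Conflict:} $\rho$ falsifies a stored clause.
\item \emph{Learning:} two stored clauses have a resolvent that $\rho$ falsifies, and the pivot is unassigned in $\rho$. The resolvent is then stored.
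\end{itemize}
\end{defi}

\begin{lem}\label{lem:convert}
A search tree with $s$ nodes yields a \WRTI{} refutation of size at most $3s$.
\end{lem}

\begin{proof}
Label a conflict leaf with the falsified clause. Label a learning leaf with the resolvent and attach the two premises as its children. Label a node that queries $y$ with $(C'\setminus\{y\})\cup(C''\setminus\{\bar y\})$, where $C'$ and $C''$ label its children for $y=0$ and $y=1$.

By induction from the leaves, every node of the search tree falsifies its label. Hence the root is labelled $\bot$. No pivot is repeated on a branch. Every stored clause that is not an axiom was obtained earlier by a resolution inference from two leaves, which is an input derivation.
\end{proof}

We build search trees during their traversal. A \emph{partial tree below} $\rho$ is a subtree with root $\rho$ in which some leaves are left \emph{open}. An open leaf is replaced by a further subtree when the traversal reaches it. This can only enlarge the set of stored clauses, which never harms our arguments.

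\begin{defi}[known clauses and dead nodes]
At a given moment, a clause is \emph{known} if it contains a stored clause. An assignment $\rho$ is \emph{dead} if $[\rho]$ is known. A non-tautological clause $C$ \emph{follows in one step on $y$} if $y$ does not occur in $C$ and both $C\cup\{y\}$ and $C\cup\{\bar y\}$ are known.
\end{defi}

Every extension of a dead assignment is dead and can serve as a conflict leaf. Suppose that $C$ follows in one step on $y$, and that a node falsifies $C$ and leaves $y$ unassigned. Then this node can serve as a leaf after which $C$ is known. Indeed, either $C$ is known already, or the two stored subclauses contain $y$ and $\bar y$ respectively and their resolvent is contained in $C$.

\begin{defi}[jobs]
Let $P$ be a set of variables. A \emph{$P$-job} of length $\ell$ is a sequence of non-tautological clauses $B\cup A_1,\dots,B\cup A_\ell$. Its \emph{base} $B$ has no variable in $P$, while the $A_i$ have only variables in $P$. We require that each clause follows in one step on a variable of $P$ once its predecessors are known.
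\end{defi}

\begin{exa}[merging]\label{ex:merge}
Let $\emptyset\ne Y\subseteq P$, let $\gamma$ assign some variables of $P\setminus Y$, and let $B$ be a non-tautological clause with no variable in $P$. Suppose that $B\cup[\gamma]\cup[\beta]$ is known for every $\beta\in\{0,1\}^Y$. List the clauses $B\cup[\gamma]\cup[\beta']$ for the inner nodes $\beta'$ of a complete decision tree on $Y$, children before parents. This is a $P$-job of length $2^{|Y|}-1$ that ends in $B\cup[\gamma]$. We call it \emph{merging over $Y$}.
\end{exa}

The next lemma executes many independent jobs below a single node.

\begin{lem}[batches]\label{lem:batch}
Let $\rho$ leave at most $n$ variables unassigned, among them all of $P$. Consider $J$ many $P$-jobs of length at most $\ell$ whose bases survive $\rho$ and have at most $W$ unassigned variables each. Suppose that at least $W+\lceil\log J\rceil+\lceil\log\ell\rceil$ variables outside $P$ are unassigned. Then there is a partial tree below $\rho$ with $O(J\ell n)$ nodes after which all clauses of all the jobs are known.
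\end{lem}

\begin{proof}
We first send the jobs to different nodes. At a node holding $h\ge2$ jobs, query any unassigned variable $y\notin P$. A job whose base mentions $y$ goes to the child that falsifies this literal. The remaining jobs are then handed out one at a time, each to a child that currently holds the fewest jobs. A child that receives one of these remaining jobs ends up with at most $\lceil h/2\rceil$ jobs.

On the route of a given job, each query therefore either assigns a variable of its base or reduces the number of jobs from $h$ to at most $\lceil h/2\rceil$. The second case occurs at most $\lceil\log J\rceil$ times. Once the job is alone, we falsify the rest of its base. At most $W+\lceil\log J\rceil$ variables have been used at this point.

Now use $\lceil\log\ell\rceil$ further variables outside $P$ to create one node for each clause of the job. Below the $i$-th of these nodes, falsify $A_i$. The resulting node falsifies $B\cup A_i$ and leaves the required pivot unassigned, so it makes $B\cup A_i$ known.

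All other leaves are left open. Every inner node lies on one of at most $J\ell$ branches of length at most $n$, which gives the size bound.
\end{proof}

\section{The hiding game}\label{sec:game}

The following game describes what is gained by pretending values for hidden variables. It does not refer to $F$.

\begin{defi}[hiding game]
The game is played on a set $V$ of $v$ variables and on $q$ initially empty \emph{tracks}. Adversary first chooses $\sigma\in\{0,1\}^V$. Each move then has three parts.
\begin{enumerate}
\item Prover names a set $Y\subseteq V$ with $|Y|=\lambda$ and a value $e\in\{0,1\}$. Let $\sigma^*$ be $\sigma$ with all variables of $Y$ set to $e$.
\item Adversary adds to each track a clause over $V$ that has at most $\lambda$ literals and is falsified by $\sigma^*$.
\item Adversary changes $\sigma$ on $Y$ in any way, or leaves it unchanged.
\end{enumerate}
Prover wins as soon as, at the end of a move, every track contains a clause falsified by $\sigma$.
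\end{defi}

\begin{prop}\label{prop:game}
Prover has a strategy that wins within $(q-1)/2$ moves.
\end{prop}

\begin{proof}
Prover plays in phases. Some tracks are declared \emph{finished}; each of these contains a clause that is falsified by $\sigma$ and remains so. Every phase either wins or finishes at least half of the unfinished tracks. Put $g:=2\lambda^3$. A phase has three parts.

\emph{Collecting blocks.} For $i=1,\dots,g$, Prover chooses a \emph{block} $Y_i$ of $\lambda$ variables. It is disjoint from $Y_1,\dots,Y_{i-1}$, and none of its variables occurs in any clause written so far. She plays $(Y_i,0)$. Let $A_{z,i}$ be the clause that is then added to track $z$.

Later blocks avoid the variables of $A_{z,i}$. So after these $g$ moves:
\begin{equation}\label{eq:block}
\text{the literals of $A_{z,i}$ on $Y_i$ are positive, and its other literals are false under $\sigma$.}
\end{equation}

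\emph{Selecting blocks.} Call a set $I\subseteq\{1,\dots,g\}$ \emph{good} for $z$ if $A_{z,i}$ has no variable in $Y_j$ whenever $i,j\in I$ are distinct. For a fixed $z$, at most $g\lambda$ ordered pairs $(i,j)$ violate this condition. A uniformly random $I$ of size $\lambda$ contains a given pair with probability at most $(\lambda/g)^2$. It therefore fails to be good with probability at most $\lambda^3/g=1/2$. Prover fixes a set $I$ of size $\lambda$ that is good for at least half of the unfinished tracks.

\emph{Clearing a block.} As long as each block $Y_i$ with $i\in I$ contains a variable of value $1$, Prover takes one such variable from each of these blocks. She calls the resulting set $Y$ and plays $(Y,1)$. In this move $\sigma^*=\sigma$. If Adversary leaves $\sigma$ unchanged, the new clauses win the game for Prover. Otherwise the number of ones in the selected blocks decreases.

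Hence after at most $\lambda^2$ moves either Prover has won or some block $Y_i$ with $i\in I$ is all zero. In the second case, let $z$ be a track for which $I$ is good. Only variables in selected blocks were changed, so \eqref{eq:block} still holds for $A_{z,i}$. Thus $\sigma$ falsifies $A_{z,i}$. Blocks of later phases avoid this clause, so it stays falsified, and we declare $z$ finished.

After $r+1$ phases no unfinished track remains. The number of moves is at most
\[
(r+1)(2\lambda^3+\lambda^2)\le(\lambda^4-1)/2\le(q-1)/2 .
\]
Finally, a new block can always be chosen. At most $q^2\lambda/2$ variables occur in written clauses, and at most $g\lambda$ lie in earlier blocks of the phase. This leaves at least $\lambda$ of the $v=q^2\lambda$ variables.
\end{proof}

\section{Replaying a refutation below a conflict}\label{sec:replay}

We now show that below a dead node we can refute its neighbours. This needs two kinds of preparation, which Section~\ref{sec:sim} will supply.

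\begin{defi}[narrow assignments]
An assignment is \emph{$n$-narrow} if it leaves at most $n$ variables unassigned and every clause of $\pi$ that survives it has at most $2n/K$ unassigned variables.
\end{defi}

Extensions of $n$-narrow assignments are $n$-narrow.

\begin{defi}[covers]
Let $Z$ be a set of $r$ variables unassigned in $\alpha$. A \emph{$Z$-cover under $\alpha$} is a family $(D_z)_{z\in\{0,1\}^Z}$ of axioms such that each $D_z$ survives $\alpha\cup z$ and
\[
E:=\bigcup_z D_z|_{\alpha\cup z}
\]
is non-tautological. We call $E$ the \emph{clause of the cover}.
\end{defi}

\begin{prop}\label{prop:replay}
Let $K<n\le S$. Let $\tau$ be a dead node that leaves at least $n/2-\lambda$ variables unassigned, among them a set $Z$ of size $r$. Let $X'$ be a set of at most $\lambda$ assigned variables such that $\tau\setminus X'$ is $n$-narrow. For $x\in X'$ put $T_x:=[\tau\setminus\{x\}]$.

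Suppose that $T_x\cup E$ is known whenever $x\in X'$ and $E$ is the clause of a $Z$-cover under $\tau^x$. Then there is a tree below $\tau$ with $2^{O(\lambda^9)}$ nodes and no open leaves after which every $T_x$ is known. In particular, every $\tau^x$ is then dead.
\end{prop}

\begin{proof}
Every node below $\tau$ is dead, so all open leaves that arise can be closed at once. Note also that every $\tau^x$ is $n$-narrow.

\medskip\noindent\emph{Step 1: the variables of the game.}
Let $U$ be the set of variables outside $Z$ that $\tau$ leaves unassigned. Since $n>\lambda^{10}$, we have $|U|\ge n/3+v$. Choose $V\subseteq U$ of size $v$ uniformly at random. An axiom that survives some $\tau^x$ has at most $2n/K$ variables in $U$. The probability that at least $\lambda$ of them lie in $V$ is at most
\[
(2n/K)^\lambda(v/|U|)^\lambda\le(6v/K)^\lambda\le2^{-\lambda}.
\]
There are at most $2^{\lambda-1}$ axioms, so we can fix a set $V$ for which this happens to none of them. Split $U\setminus V$ into two sets $H_0$ and $H_1$ of size at least $n/7$ each.

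\medskip\noindent\emph{Step 2: positions.}
For each $x\in X'$ we play the hiding game on $V$, with one track for each $z\in\{0,1\}^Z$. Prover follows a fixed strategy from Proposition~\ref{prop:game}. We keep a clause $M$ over $H_0\cup H_1$, initially empty, and restrict Adversary as follows. In each move he must choose, for each $z$, an axiom $D_z$ that survives $\tau^x\cup\sigma^*\cup z$, in such a way that
\[
M':=M\cup\bigcup_z D_z|_{\tau^x\cup\sigma^*\cup z}
\]
is non-tautological. He adds the literals of $D_z$ on $V$ to track $z$, and $M$ is replaced by $M'$. By Step~1 this is a legal answer in the hiding game.

A \emph{position} $p$ consists of $x$ and a sequence of complete moves from some initial assignment, including the chosen axioms. Play stops when Prover has won. The \emph{depth} of $p$ is its number of moves, which is at most $\Delta:=\lfloor(q-1)/2\rfloor$. There are at most
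\[
\lambda\cdot2^v\cdot q\cdot(S^q2^\lambda)^q=2^{O(\lambda^9)}
\]
positions. Using the current values of $M$ and $\sigma$, put
\[
C(p):=T_x\cup M\cup[\sigma].
\]
We will make all these clauses known, in order of decreasing depth.

Suppose first that Prover has won in $p$. Then for each $z$ some axiom $D_z$ chosen for track $z$ has its literals on $V$ falsified by $\sigma$. This axiom survives $\tau^x\cup z$, and $D_z|_{\tau^x\cup z}\subseteq M\cup[\sigma]$. These axioms form a $Z$-cover under $\tau^x$, so $C(p)$ is known by hypothesis.

\medskip\noindent\emph{Step 3: undoing one move.}
Let $p$ be a position that is not won, and let $(Y,e)$ be Prover's next move, with pretended assignment $\sigma^*$. For a family $L=(L_z)_z$ of clauses of $\pi$ in which each $L_z$ survives $\tau^x\cup\sigma^*\cup z$, put
\[
C(p,L):=T_x\cup M\cup[\sigma\setminus Y]\cup\bigcup_z L_z|_{\tau^x\cup\sigma^*\cup z}.
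\]
This clause mentions neither $Y$ nor $Z$. We call it a \emph{level-$i$ clause} of $p$ if it is non-tautological and every $L_z$ is an axiom or one of $C_1,\dots,C_i$.

Taking $L_z=C_S=\bot$ for all $z$ gives a level-$S$ clause contained in $C(p)$. So it suffices to make all levels known. We use two claims.

\smallskip
\emph{Claim A. If the clauses of all successors of $p$ are known, then every level-$0$ clause of $p$ is the last clause of a $V$-job of length less than $2^\lambda$.}

A family $L$ that defines a level-$0$ clause is a permitted choice of Adversary, and $C(p,L)=T_x\cup M'\cup[\sigma\setminus Y]$. For every $\beta\in\{0,1\}^Y$, the clause $C(p,L)\cup[\beta]$ belongs to the successor in which Adversary chooses $L$ and then sets $Y$ to $\beta$. Merging over $Y$ proves the claim.

\smallskip
\emph{Claim B. Suppose that all level-$(i-1)$ clauses of $p$ are known. Then each level-$i$ clause of $p$ is known, or else $C_i$ has its pivot in $H_0\cup H_1$ and the clause follows in one step on this pivot.}

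If $C_i$ is an axiom, the two levels coincide. Otherwise let $C_i$ be the resolvent of $C'\ni y$ and $C''\ni\bar y$, and let $C(p,L)$ be a level-$i$ clause.

Suppose that $y\notin H_0\cup H_1$. Then each $\tau^x\cup\sigma^*\cup z$ assigns $y$. Wherever $L_z=C_i$, replace it by the premise whose literal on $y$ is false under this assignment. This gives a level-$(i-1)$ clause contained in $C(p,L)$.

Suppose that $y\in H_0\cup H_1$. Replacing every occurrence of $C_i$ in $L$ by $C'$ gives a subset of $C(p,L)\cup\{y\}$. Replacing every occurrence by $C''$ gives a subset of $C(p,L)\cup\{\bar y\}$. If $C(p,L)$ mentions $y$, then one of these is a level-$(i-1)$ clause contained in $C(p,L)$. If it does not, then both are level-$(i-1)$ clauses, and $C(p,L)$ follows in one step on $y$. This proves the claim.

\medskip\noindent\emph{Step 4: the tree.}
Below $\tau$, query all of $Z$. This creates $q\ge2\Delta+1$ nodes, which we use from left to right. For $d=\Delta-1,\dots,0$, the next two of these nodes treat all positions of depth $d$ that are not won. Inductively, the clauses of all positions of depth $d+1$ are known at this moment.

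At the first node, we execute all the jobs from Claim~A as one batch with $P=V$. Afterwards all level-$0$ clauses are known.

At the second node, we query all of $V$ in a fixed order, with value $0$ first. For a position $p$, consider the $2^\lambda$ resulting nodes that agree with $\sigma\setminus Y$. From left to right, they fall into $2^{\lambda-1}\ge S$ consecutive pairs. The two nodes of a pair differ in exactly one variable, so their numbers of ones on $V$ have different parities. If the pivot of $C_i$ lies in $H_b$, we schedule the level-$i$ clauses of $p$ at the node of parity $b$ in the $i$-th pair.

When the traversal reaches a node of parity $b$, we take all clauses scheduled there that are not yet known, over all positions. By Claim~B and induction on $i$, each of them is an $H_b$-job of length one. We execute these jobs as one batch with $P=H_b$. In this way all levels of every position of depth $d$ become known, and hence so does its clause.

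After depth $0$, the clause $T_x\cup[\sigma]$ is known for every $x\in X'$ and every $\sigma\in\{0,1\}^V$. At one more of the $q$ nodes, a final batch merges over $V$ and makes every $T_x$ known.

\medskip\noindent\emph{Step 5: the hypotheses of Lemma~\ref{lem:batch}.}
Each base survives the node at which its batch is executed. Indeed, $\tau$ falsifies $T_x$, and no base mentions $Z$. If $P=V$, no base mentions $V$ either. If $P=H_b$, the literals of the base on $V$ form $[\sigma\setminus Y]$, which the node falsifies by the choice of schedule.

The unassigned variables of a base come from at most $(\Delta+1)q\le q^2$ clauses of $\pi$ that survive $\tau^x$. So we may take $W\le2q^2n/K\le8n/\lambda^2$. In every batch, $\log J$ and $\log\ell$ are $O(\lambda^9)=O(n/\lambda)$. At least $n/7$ variables outside $P$ are unassigned. Hence Lemma~\ref{lem:batch} applies.

There are at most $q2^v$ batches, each with $2^{O(\lambda^9)}$ nodes, which gives the size bound.
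\end{proof}

\section{The simulation}\label{sec:sim}

For an assignment $\rho$, let $n(\rho)$ be the number of unassigned variables and $m(\rho)$ the number of surviving axioms. Since $F$ is unsatisfiable, $m(\rho)\ge1$.

\begin{defi}[exits]
An extension $\rho'$ of $\rho$ is an \emph{exit for $\rho$} if $n(\rho')\,m(\rho')\le n(\rho)\,m(\rho)/2$.
\end{defi}

Extensions of exits are exits. Our aim is a small partial tree below $\rho$ whose open leaves are all exits. We begin by removing wide clauses and frequent literals.

\begin{lem}\label{lem:popular}
Let $n:=n(\rho)>K$. There is a decision tree below $\rho$ with $2^{O(\lambda^{12})}$ nodes in which every leaf $\rho_0$ has the following properties:
\begin{enumerate}
\item[(i)] $\rho_0$ is $n$-narrow;
\item[(ii)] every literal on an unassigned variable occurs in fewer than $m(\rho_0)/K$ of the surviving axioms.
\end{enumerate}
\end{lem}

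\begin{proof}
At each node consider two sets. The first consists of the surviving axioms. The second consists of the surviving clauses of $\pi$ that have more than $2n/K$ unassigned variables. Both sets can only shrink along a branch.

If a literal on an unassigned variable occurs in at least a $1/K$ fraction of one of these sets, and that set is non-empty, we query its variable. Otherwise we stop. There are at most $2n$ literals on unassigned variables. By averaging, we therefore never stop while the second set is non-empty. So every leaf satisfies (i) and (ii).

Making the chosen literal true multiplies the size of one of the sets by at most $1-1/K$. This happens at most $2(K\ln S+1)\le2K\lambda$ times on a branch. A branch is determined by the steps at which it happens. Hence there are at most $(n+1)^{2K\lambda}=2^{O(\lambda^{12})}$ leaves.
\end{proof}

The next lemma supplies the covers required by Proposition~\ref{prop:replay} and spreads a conflict over a subcube.

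\begin{lem}\label{lem:spread}
Let $\rho$, $n$ and $\rho_0$ be as in Lemma~\ref{lem:popular}. Then there is a partial tree below $\rho_0$ with $2^{O(\lambda^9)}$ nodes whose open leaves are all exits for $\rho$.
\end{lem}

\begin{proof}
Throughout this proof, exits are exits for $\rho$. We may assume that $\rho_0$ is not an exit.

The surviving axioms, restricted by $\rho_0$, form an unsatisfiable CNF with at most $S$ clauses. One of them has at most $\log S$ literals, since otherwise a random assignment would satisfy all of them with positive probability. Let $X$ be the set of variables of this restricted axiom, so that $|X|\le\lambda$. Let $Z$ be any set of $r$ further unassigned variables.

An extension $\alpha$ of $\rho_0$ that is not an exit has $n(\alpha)>n/2$ and $m(\alpha)>m(\rho_0)/2$. By (ii), at most $2(\lambda+r)m(\rho_0)/K\le m(\rho_0)/2$ of the axioms surviving $\rho_0$ mention $X\cup Z$. Consequently:
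\begin{equation}\label{eq:free}
\text{if $\alpha\supseteq\rho_0$ is not an exit, then some axiom surviving $\alpha$ has no variable in $X\cup Z$.}
\end{equation}

We define a recursive procedure $\textsc{Spread}(\alpha,X',a)$. Its arguments are a node $\alpha\supseteq\rho_0$, a set $X'\subseteq X$ and an assignment $a\in\{0,1\}^{X'}$. We require that $\alpha$ leaves $X'\cup Z$ unassigned and that $\alpha\cup a$ is dead. The procedure builds a partial tree below $\alpha$ whose open leaves are exits. The initial call has $\alpha=\rho_0$ and $X'=X$, with $a$ falsifying the chosen axiom.

If $X'=\emptyset$, then $\alpha$ is a conflict leaf. Otherwise we associate a \emph{target} with each $x\in X'$ and each $Z$-cover $(D_z)_z$ under $\alpha\cup a^x$. If $E$ is the clause of the cover, the target is
\[
E\cup[\alpha]\cup[a\setminus\{x\}].
\]
There are at most $t:=\lambda S^q$ targets.

Each target is the last clause of an $(X'\cup Z)$-job of length $q$ with base $B:=E\cup[\alpha]$. To see this, note that $B\cup[a^x]\cup[z]$ contains the axiom $D_z$ for every $z$. Merging over $Z$ gives $B\cup[a^x]$. The clause $B\cup[a]$ is known because $\alpha\cup a$ is dead. So the target follows in one further step on $x$.

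The procedure now \emph{visits} certain nodes $\alpha'\supseteq\alpha$ that leave $X'\cup Z$ unassigned, starting with $\alpha$. At each visit it takes the first of the following cases that applies.

\medskip\noindent\underline{Case 1:} $\alpha'$ is an exit. We leave it open.

\medskip\noindent\underline{Case 2:} Some target is not yet known, and the clause $E$ of its cover survives $\alpha'$.

Query the unassigned variables of $E$ one after another, exploring the falsifying value first. If the node that falsifies $E$ is not an exit, continue in the same way and falsify an axiom given by \eqref{eq:free}. We reach a node that is an exit or is dead, and that falsifies the base $B$.

No variable of $X'\cup Z$ has been queried, and by (i) at most $(q+1)\cdot2n/K$ other variables have been. So at least $n/3$ variables outside $X'\cup Z$ are still unassigned. Lemma~\ref{lem:batch}, applied to the single job of this target, makes the target known. The open leaves of that batch are exits or are dead, and we close the dead ones.

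Afterwards we visit the side branches created while falsifying $E$ and the axiom, in the order of the traversal. There are at most $n$ of them.

\medskip\noindent\underline{Case 3:} Every target whose clause $E$ survives $\alpha'$ is known.

Write $X'=\{x_1,\dots,x_k\}$. Query $x_1,\dots,x_k$ in this order, exploring the value given by $a$ first. The first node reached in this way is $\tau:=\alpha'\cup a$. It is dead and leaves more than $n/2-\lambda$ variables unassigned, including $Z$. Moreover, $\tau\setminus X'=\alpha'$ is $n$-narrow.

We check the remaining hypothesis of Proposition~\ref{prop:replay}. Let $(D_z)_z$ be a $Z$-cover under $\tau^x$, with clause $E'$. The same family is a $Z$-cover under $\alpha\cup a^x$. Its clause $E$ there consists of $E'$ and some literals that $\alpha'$ makes false. So $E$ survives $\alpha'$, and its target is known. This target is contained in
\[
E'\cup[\alpha']\cup[a\setminus\{x\}]=E'\cup T_x ,
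\]
as required. We place the tree of Proposition~\ref{prop:replay} below $\tau$. After its traversal, $\tau^{x_j}$ is dead for every $j$.

It remains to treat the $k$ side branches. The $j$-th of them, $\alpha_j$, extends $\alpha'$, agrees with $a$ on $x_1,\dots,x_{j-1}$ and disagrees with $a$ on $x_j$. Let $a_j$ be the restriction of $a$ to $X_j:=\{x_{j+1},\dots,x_k\}$. Then $\alpha_j\cup a_j=\tau^{x_j}$ is dead, so we may call $\textsc{Spread}(\alpha_j,X_j,a_j)$.

\medskip
We now bound the size. Within one call, not counting its recursive calls, Case~2 occurs at most once for each target, because a known clause stays known. Hence the call makes at most $1+tn=2^{O(\lambda^5)}$ visits. Each visit creates $2^{O(\lambda^9)}$ nodes and at most $\lambda$ recursive calls. The recursion has depth at most $\lambda$, since $X'$ shrinks. So there are $2^{O(\lambda^6)}$ visits in all, and $2^{O(\lambda^9)}$ nodes.
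\end{proof}

We can now combine these results.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Below any node $\rho$ we build a partial tree, called a \emph{stage}, as follows. If $n(\rho)\le K$, we query all remaining variables. Every leaf then falsifies an axiom. If $n(\rho)>K$, we take the tree of Lemma~\ref{lem:popular} and apply Lemma~\ref{lem:spread} at each of its leaves. In both cases the stage has $2^{O(\lambda^{12})}$ nodes, and its open leaves are exits for $\rho$.

Start with a stage at the empty assignment, and begin a new stage whenever the traversal reaches an open leaf. The product $n(\rho)m(\rho)$ is initially at most $S^2$ and at least halves from one stage to the next. A stage with $n(\rho)m(\rho)\le K$ has no open leaves. So stages are nested at most $2\lambda$ deep. We obtain a search tree with
\[
\bigl(2^{O(\lambda^{12})}\bigr)^{2\lambda}=2^{O(\lambda^{13})}
\]
nodes, and Lemma~\ref{lem:convert} turns it into a \WRTI{} refutation.

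The only non-explicit choices are the set $V$ in Proposition~\ref{prop:replay} and the set $I$ in Proposition~\ref{prop:game}. Both can be found by exhaustive search in time $2^{O(\lambda^{10})}$. All other steps enumerate families of size $2^{O(\lambda^{13})}$ and test inclusions between clauses. This gives the time bound.
\end{proof}

\section{The simulation order of restart-free systems}\label{sec:order}

Call two proof systems \emph{quasi-polynomially equivalent} if every refutation of size $S$ in either system can be turned into a refutation of the same formula of size $2^{(\log S)^{O(1)}}$ in the other.

\begin{cor}\label{cor:equiv}
Resolution, pool resolution, \WRTL, \WRTI{} and non-greedy \textsc{DLL-L-UP} are quasi-polynomially equivalent.
\end{cor}

\begin{proof}
Resolution simulates each of the other systems. The converse follows from Theorem~\ref{thm:main} and Proposition~\ref{prop:known}, since every \WRTI{} refutation is a \WRTL{} refutation.
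\end{proof}

In particular, neither the formulas of \cite{BT26} nor any others separate pool resolution from resolution exponentially. The corollary also bounds the gaps between the restart-free systems themselves, several of which were left open in \cite{BHJ08}. For example, allowing arbitrary lemmas instead of input lemmas saves at most a quasi-polynomial amount.

The usual ways of eliminating weakening, or of restricting a proof, fail for trees with lemmas. They discard subtrees that may contain lemmas needed later. Passing through resolution avoids this problem.

\begin{cor}
Let $F$ have a \WRTL{} refutation of size $S$, possibly using weakening. Then $F$, and every restriction of $F$ by an assignment, has a \WRTI{} refutation of size $2^{O(\log^{13}S)}$.
\end{cor}

\begin{proof}
Convert the refutation into a resolution refutation and restrict it. Neither operation increases the size. Then apply Theorem~\ref{thm:main}.
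\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have determined the strength of pool resolution and \WRTI{} up to quasi-polynomial factors: both are as strong as resolution. Earlier simulations added variables in order to create room for learning. Our construction shows that the variables of any formula already provide this room.

The simulation is not a practical algorithm. It needs the refutation in advance, and it does most of its work below conflicts, where a real solver would backtrack. We close with three questions.
\begin{itemize}
\item Does a quasi-polynomial simulation also hold for \RTL{} or \RTI? Our trees query variables that do not occur in the clauses learned beneath them, so w-resolution is essential to the argument.
\item How much of the construction can be carried out by a search that must backtrack as soon as it finds a conflict?
\item How far can the exponent $13$ be lowered? We have made no attempt to optimise it.
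\end{itemize}

\end{document}
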